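\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CFK}{\widehat{CFK}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\tC}{\widetilde C}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}

\begin{document}
\title{Floer Homology and Simplicial Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely generated filtered chain complex over $\Z$ with the homology of a point is, up to an acyclic summand, the knot Floer complex of a knot in $S^3$. In particular, knot Floer homology can contain arbitrary torsion, and the invariants $\tau$ defined over fields of different characteristics are linearly independent. We also find integer homology spheres with arbitrary torsion in $\HF$. The proofs use Heegaard diagrams in which the simplices of a given flag complex appear as generators.
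\end{abstract}
\maketitle

\section{Introduction}

This paper is about the knot Floer complex with integer coefficients. To a knot $K\subset S^3$, Ozsv\'ath and Szab\'o \cite{OS2} and Rasmussen \cite{Ra} associate a filtered complex $\CFK(K)$ whose homology is $\Z$. The main theorem of \cite{Ra} says that over a field, its minimal model $\CF_r(K)$ is an invariant of $K$. Over $\Z$, the filtered homotopy type is an invariant \cite{OS2}.

Over a field, any filtered complex is a sum of single generators and cancelling pairs. Over $\Z$ there are many more possibilities, and the question we address is ``Which of them come from knots?'' To our knowledge, no knot has been shown to have a complex which distinguishes one field from another. The answer turns out to be that they all occur.

\subsection{The range of the invariant}
Filtered complexes are always finitely generated and free, and $\simeq$ denotes filtered chain homotopy equivalence. Our main result is

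\begin{tm}\label{T1}
Let $C$ be a filtered complex over $\Z$. There are a knot $K\subset S^3$ and an acyclic filtered complex $N$ with
\[ \CFK(K)\simeq C\oplus N \]
if and only if $H_*(C)\cong\Z$, supported in degree $0$.
\end{tm}

The summand $N$ cannot be omitted, since knot complexes satisfy symmetry conditions and further restrictions \cite{HW}. We do not determine which complexes occur with $N=0$, and we make no realization claim for the doubly filtered complex $CFK^\infty$. For the algebraic side of the latter problem over $\Z/2$, see Popovi\'c \cite{Po}.

\subsection{Torsion}
Ozsv\'ath and Szab\'o report that an extensive search found no knot with torsion in $\HFK$ \cite[\S9]{OS6}; see also \cite{Dr}.

\begin{tm}\label{T2}
Every finitely generated bigraded abelian group is a direct summand of $\HFK(K;\Z)$ for some knot $K$. Every finite abelian group is a direct summand of the top group $\HFK(K,g(K);\Z)$ for some $K$.
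\end{tm}

Thus Rasmussen's invariant $\CF_r(K)$ depends on the field, and the reduction used to define it \cite[Lemma 4.5]{Ra} cannot in general be carried out with free complexes over $\Z$.

\subsection{The level of the generator}
For $p$ a prime or $0$, let $\tau_p(K)$ be the lowest filtration level which carries the homology of $\CFK(K)$ over a field of characteristic $p$. This is the concordance homomorphism of \cite{OS5}, called $s(K)$ in \cite{Ra}. Its analogue in Khovanov homology is known to depend on the field (see \cite{LZ}).

\begin{tm}\label{T3}
A sequence of integers $(t_0,t_2,t_3,t_5,\dots)$ is equal to $(\tau_p(K))_p$ for some knot $K$ if and only if $t_p=t_0$ for all but finitely many $p$. In particular, the $\tau_p$ are linearly independent.
\end{tm}

\subsection{Surgeries}
Jabuka and Mark \cite{JM} found torsion in $HF^+$ of a surface times a circle. We know of no earlier example for a rational homology sphere. Let $h_k$ denote the local $h$-invariants of \cite[\S7]{Ra}, which determine the correction terms of positive integer surgeries.

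\begin{tm}\label{T4}
Every finite abelian group is a direct summand of $\HF(Y;\Z)$, where $Y$ is $+1$ surgery on some knot. For each $n>1$ there is a knot of genus $g$ for which $h_{g-1}$ is $0$ over fields whose characteristic divides $n$, and $1$ over all other fields.
\end{tm}

\subsection{Method}
Imagine a collection of polygons in a Heegaard surface, each of which is the domain of a differential. If two of them end at the same corner, no generator can be the source of both. The generators connected by these polygons are then the independent sets of a graph, and they span the chain complex of a flag complex. Most of our work goes into fitting such a picture into a diagram for a knot in $S^3$. Sections 3--5 do this for the lowest filtration level, which is already enough to produce torsion and to prove Theorem~\ref{T4}. Sections 6 and 7 take care of the rest of the filtration.

Several of the tools are borrowed. The count of holomorphic polygons and the cancellation by an area filtration come from \cite{Ra}. Section 3 uses the diagrams for the contact class due to Honda, Kazez and Mati\'c \cite{HKM1,HKM2}, and the finger moves of Baldwin and Vela-Vick \cite{BV}. Its conclusion is a chain-level form of Juh\'asz's description of the extreme knot Floer group \cite{Ju}. The winding construction of Section 6.2 is modeled on Hedden's diagrams for cables \cite{He}.

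\section{Domains and Filtrations}

\subsection{Filtered complexes}
A \emph{filtered complex} is a graded complex $C$ over $\Z$ with a finite homogeneous basis and an integer function $A$ on the basis, such that the span $F_kC$ of the basis elements with $A\le k$ is a subcomplex for each $k$. A filtered map which is a quasi-isomorphism on every $F_k$ is a filtered homotopy equivalence.

\begin{lem}\label{retract}
If $F_kC\to C$ is a quasi-isomorphism, then $C=F_kC\oplus N$ as filtered complexes, with $N$ acyclic.
\end{lem}
\begin{proof}
The quotient is free and acyclic, so there is a chain retraction $C\to F_kC$. Any such retraction is filtered. Take $N$ to be its kernel.
\end{proof}

For a finite simplicial complex $X$, we write $\tC(X)$ for the augmented chain complex, which includes the empty simplex. If $\sigma$ is a maximal simplex, the coefficient of $\sigma$ defines a chain map $\pi_\sigma\colon\tC(X)\to\Z$. We shift homological degrees without comment.

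\subsection{Heegaard diagrams}
We use integer coefficients, as in \cite{OS1,OS2}. Every closed diagram $(\Sigma,\alpha,\beta,w)$ below represents $S^3$. Thus any two generators are joined by a unique domain with $n_w=0$, and coherent orientations are unique up to changing the signs of generators. A second point $z$ determines a knot. It also determines a filtration $A_z$ on $\CF$, up to a shift, by
\[ A_z(\x)-A_z(\y)=n_z(D)-n_w(D), \]
where $D$ is any domain from $\x$ to $\y$. The result is $\CFK$ of that knot. Its filtered homotopy type is an invariant, and connected sum corresponds to tensor product \cite[Theorems 3.1 and 7.1]{OS2}.

At a point $q\in\alpha\cap\beta$, two opposite quadrants are \emph{initial}, meaning that a bigon occupying one of them starts at $q$. The other two are \emph{terminal}. For a 2-chain $D$, let $\delta_q(D)$ be the sum of its terminal multiplicities at $q$ minus the sum of its initial ones. A domain from $\x$ to $\y$ satisfies
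\begin{equation}\label{delta}
\delta_q(D)=[q\in\y]-[q\in\x]\qquad\text{for all }q.
\end{equation}
We need three standard facts about holomorphic disks.

\smallskip\noindent
(F1) Only nonnegative domains contribute to the differential, and their contributions are local. If $D$ vanishes near a common coordinate of $\x$ and $\y$, the two curves through that coordinate may be ignored. A domain of index one made up of two disjoint nonzero pieces does not contribute \cite[\S9.4]{Ra}, \cite{Li}.

\smallskip\noindent
(F2) An embedded polygon with convex corners, containing no coordinates of $\x$ or $\y$ other than its corners, has index one and contributes $\pm1$ \cite[Lemma 9.11]{Ra}.

\smallskip\noindent
(F3) An isotopy of the curves which avoids $w$ induces a chain homotopy equivalence. This map and its inverse count classes of index $0$, and the homotopies count classes of index $-1$. All these classes have $n_w=0$, and have nonnegative multiplicity at every point not crossed by the isotopy \cite{OS1}, \cite[\S5.3]{Ra}.

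\section{Tethers and Seifert Surfaces}

We begin with a way of recognizing the lowest filtration level of a knot in a diagram which has only one basepoint.

\begin{defn}
A \emph{tether} is an embedded loop $c$ based at $w$ which meets $\alpha\cup\beta$ in a single point $x(c)\in\alpha\cap\beta$, where it passes from one initial quadrant to the other. A \emph{bouquet} $\B$ is a set of tethers $c_1,\dots,c_{2g}$, disjoint except at $w$, such that the points $x(c_i)$ lie on distinct $\alpha$ curves and on distinct $\beta$ curves, and the ends of the tethers occur around $w$ in the order
\[ c_1c_2c_1c_2\ \ c_3c_4c_3c_4\ \cdots. \]
We call each pair $c_{2i-1},c_{2i}$ a \emph{block}.
\end{defn}

A regular neighborhood of $\B$ is a surface of genus $g$ with connected boundary. Its boundary is a knot $K(\B)\subset S^3$.

Let $C(\B)\subset\CF$ be spanned by the generators containing every $x(c_i)$. We assume there is at least one. A domain with $n_w=0$ vanishes in the initial quadrants at $x(c_i)$. If it is nonnegative near $x(c_i)$, then $\delta_{x(c_i)}\geq0$. By (\ref{delta}), $C(\B)$ is therefore a subcomplex. For the same reason, it is preserved by the maps and homotopies of (F3) when the isotopy is supported away from $\B$.

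\begin{prop}\label{bottom}
Let $z_0$ be a point away from $\B$. After an isotopy of the $\beta$ curves which avoids $\B$ and $z_0$, there is a point $z$ such that $(w,z)$ represents $K(\B)$, and the following holds. The span $F$ of the generators with minimal $A_z$ contains $C(\B)$, and $C(\B)\to F$ is a filtered homotopy equivalence with respect to $A_{z_0}$.
\end{prop}

\begin{proof}
Let $S_0$ be a thin neighborhood of $\B$. The curves meet $\partial S_0$ in $4g$ pairs of points, one pair for each terminal quadrant at the $x(c_i)$. Traverse $\partial S_0$ in the direction for which the $\alpha$ point of each pair comes first, starting between two blocks, and number the pairs $1,\dots,4g$. Pairs $4i+1$ and $4i+3$ come from one tether, and pairs $4i+2$ and $4i+4$ from the other tether of its block.

Let $S$ be the union of $S_0$ and a collar. Cut the collar at our starting point and draw it as a rectangle with $\partial S_0$ along the bottom. The curves cross it in strands $a_1,b_1,a_2,b_2,\dots$, where $a_P\subset\alpha$ and $b_P\subset\beta$. Isotope the $b_P$ to the right, so that the order along the top becomes
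\[ a_1,\dots,a_{4g},\ b_1,\dots,b_{4g}, \]
and undo this move in a second collar outside $S$. We do this so that $b_P$ crosses $a_Q$ once if $P<Q$, at a point which we call $(P,Q)$, and otherwise not at all. Slide $w$ up the cut to $\partial S$, and put $z$ on $\partial S$ between $a_{4g}$ and $b_1$. These two points divide $\partial S$ into an arc missing $\alpha$ and an arc missing $\beta$, so they represent $K(\B)$.

We next find $A_z$. Given a domain $D$ and a horizontal line in the collar, add up the jumps in the multiplicity of $D$ as the line crosses the strands $a_Q$ from left to right. At the bottom, this sum is $\sum_i\delta_{x(c_i)}(D)$. The upper and lower quadrants at a crossing $q=(P,Q)$ are terminal, so the sum increases by $\delta_q(D)$ as the line passes $q$. At the top it is $n_z(D)-n_w(D)$. By (\ref{delta}),
\[ A_z(\x)=\text{constant}-|\x\cap S|. \]
Only $2g$ of the $\alpha$ curves meet $S$. Thus $F$ is spanned by the generators with $2g$ coordinates in $S$, and it contains $C(\B)$.

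Such a generator uses each of the $2g$ $\alpha$ curves and $2g$ $\beta$ curves once inside $S$. For each coordinate $(P,Q)$, the block of $P$ is no later than the block of $Q$. Summing over the coordinates, we see that the two blocks must always be equal. Number the pairs in one block $1,\dots,4$, and call its tether points $x$ (pairs $1,3$) and $x'$ (pairs $2,4$). There are seven possibilities for the two coordinates in this block. One is $\{x,x'\}$. The other six are matched by three rectangular regions:
\begin{align*}
R_1&\colon\{(1,2),(2,3)\}\to\{(1,3),x'\},\\
R_2&\colon\{(2,3),(3,4)\}\to\{x,(2,4)\},\\
R_3&\colon\{(1,3),(2,4)\}\to\{(1,4),(2,3)\}.
\end{align*}
No other nonzero combination $\sum n_iR_i$ with $n_i\ge 0$ joins two of the seven. Indeed, if $n_1>0$, then (\ref{delta}) at $(1,2)$ shows that $n_1=1$ and that the source is $\{(1,2),(2,3)\}$. Applying (\ref{delta}) at $(3,4)$ and $(2,4)$ gives $n_2=n_3=0$. The case $n_2>0$ is symmetric, and if $n_1=n_2=0$ then $n_3\le1$.

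Give these $3g$ rectangles area $0$ and all other regions area $1$, and filter $F/C(\B)$ by area. By (F2), the associated graded complex is a sum of cubes of positive dimension with $\pm1$ on every edge. Each is the cone of an isomorphism, so it is acyclic. The rectangles miss $z_0$, so the same argument applies to each level of $A_{z_0}$.
\end{proof}

The seven generators above form a familiar piece of the bordered algebra of the torus \cite{LOT}.

\section{Heegaard Diagrams from Graphs}

Fix a finite flag complex $X$ with $\widetilde H_*(X)\neq0$, and a maximal simplex $\sigma$. The simplices of $X$ are the independent sets in the graph $G$ whose edges are the non-edges of $X$. Since $X$ is not a cone, $G$ has no isolated vertices. Since $\sigma$ is maximal, every vertex outside $\sigma$ has a neighbor in $\sigma$.

\subsection{The graph and its polygons}
Call an edge of $G$ \emph{inner} if it has an end in $\sigma$, and \emph{outer} otherwise. We modify $G$ in three steps.
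\begin{enumerate}
\item Add parallel copies of inner edges, and order the edges cyclically at each vertex, so that an outer edge is always followed by an inner edge. Make the number of inner edges even.
\item At each $v\in\sigma$, insert after every edge a new edge $l$ which joins $v$ to a new vertex, called a \emph{leaf}.
\item Give each leaf a second, \emph{loose} edge $f$, which has no other end.
\end{enumerate}
Let $\widehat X$ be the complex of independent sets of the new graph. (Loose edges impose no condition.) The simplices containing no leaves form $X$, and $\sigma$ is still maximal in $\widehat X$. If we choose one leaf at each vertex of $\sigma$, these leaves and $\sigma$ span a join of $0$-spheres containing $\sigma$. Therefore
\begin{equation}\label{onto}
\pi_\sigma\colon\widetilde H_*(\widehat X)\to\Z\quad\text{is onto.}
\end{equation}

For each vertex $v$ of valence $d$, take an oriented $2d$-gon $D_v$ whose sides are labeled alternately $\alpha$ and $\beta$. Its corners are alternately initial and terminal. Label the terminal corners by the edges at $v$, in cyclic order. If $e$ joins $v$ and $v'$, identify the two corners labeled $e$ to a point $t_e$, placing $D_v$ and $D_{v'}$ in opposite quadrants. If $e$ is loose, $t_e$ is just the corner labeled $e$.

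The $\alpha$ sides through $t_e$ form an arc, as do the $\beta$ sides. Thicken the union of the polygons to an oriented surface, extend the arcs slightly to reach its boundary, and close up each arc over a band of its own. We obtain a surface $\Sigma_0$ with curves $\alpha_e$ and $\beta_e$ for every edge $e$. We call them the \emph{graph curves}. With the appropriate direction for the cyclic orders, their intersections are:
\begin{itemize}
\item the points $t_e\in\alpha_e\cap\beta_e$;
\item one initial corner of $D_v$ in $\alpha_e\cap\beta_{e'}$ whenever $e'$ follows $e$ at $v$.
\end{itemize}
Every region other than the $D_v$ meets $\partial\Sigma_0$.

\begin{lem}\label{product}
The sutured manifold obtained from $\Sigma_0\times[-1,1]$ by attaching two-handles along the $\alpha_e\times\{-1\}$ and $\beta_e\times\{1\}$ is a product.
\end{lem}
\begin{proof}
If some curve meets the opposite family in exactly one point, the two curves through that point cancel, and the intersections among the others are unchanged. We use this to cancel everything.

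Consider a leaf, with edges $l$ and $f$, and let $e^-,l,e^+$ be consecutive at the other end of $l$. The polygon of the leaf is a rectangle with sides on $\alpha_l,\beta_f,\alpha_f,\beta_l$. Slide $\alpha_l$ over $\alpha_f$ using this rectangle as the band. The new curve $\alpha_l'$ misses $\beta_l$ and $\beta_f$, and its only intersection is a single point on $\beta_{e^+}$. Do this for every leaf.

Now $\beta_f$ meets only $\alpha_f$, so these cancel. Next $\alpha'_l$ cancels $\beta_{e^+}$. After this $\beta_l$ meets only $\alpha_{e^-}$, once, and these cancel too. As $l$ varies, each inner edge occurs exactly once as $e^+$ and once as $e^-$. So only the curves of the outer edges remain. For such an edge, $\alpha_e$ now meets only $\beta_e$, at $t_e$, because the edges which follow $e$ are inner.
\end{proof}

\subsection{Closing up}
Let $\Sigma_1$ be any surface with connected boundary obtained by attaching bands to $\Sigma_0$. It defines a product sutured manifold $R\times[-1,1]$, where $R$ is connected and has one boundary component. Adding bands if necessary, we assume that $R$ has genus $g_0>0$.

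Let $J$ be the left-handed $(2,2g_0+1)$ torus knot, with fiber surface $S$. Identify $R\times[-1,1]$ with the complement of $S\times(-1,1)$ in $S^3$. Then $\Sigma_1\cup S$ is a Heegaard surface for $S^3$. Indeed, compressing either side along the graph curves leaves a copy of $S\times[0,1]$.

Write $S$ as a disk containing $w$ with $2g_0$ bands attached, in the pattern of a bouquet. In each band draw two copies of the cocore, one labeled $\alpha$ and one $\beta$. Make them cross once, so that the core of the band runs through the initial quadrants. Each $\alpha$ arc, times an interval, is a compressing disk for the corresponding copy of $S\times[0,1]$. So it can be completed to an attaching curve by an arc in $\Sigma_1$ which misses the $\alpha_e$. The same is true for $\beta$. We call these the \emph{closing curves}. We now have a Heegaard diagram for $S^3$, and the cores of the bands form a bouquet $\B_0$ with $K(\B_0)=J$.

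\begin{prop}\label{model}
$C(\B_0)=\I\oplus\I'$, where $\I\cong\tC(\widehat X)$ and $\I'$ is acyclic. Both $C(\B_0)\to\CF$ and $\pi_\sigma\colon\I\to\Z$ are quasi-isomorphisms.
\end{prop}

\begin{proof}
Let $D$ be a nonnegative domain with $n_w=0$ between generators of $C(\B_0)$. By (\ref{delta}), it vanishes in all four quadrants at each tether point. Its boundary therefore contains no part of a closing curve. It follows that $D$ vanishes on $S$ and is a combination of the $D_v$.

For each simplex $T$ of $\widehat X$, let $\y_T$ consist of the tether points, the initial corners of the $D_v$ with $v\in T$, and the $t_e$ for which $e$ has no end in $T$. This is a generator, since an edge has at most one end in $T$.

Suppose a generator $\y$ is joined to some $\y_T$ by a combination of the $D_v$. Then there is a domain $\sum u_vD_v$ from $\y$ to $\y_\emptyset$. Applying (\ref{delta}) at an initial corner of $D_v$ gives $u_v\in\{0,1\}$. Applying it at $t_e$ gives $u_v+u_{v'}\le1$ whenever $e$ joins $v$ and $v'$. So $\y=\y_{T'}$ for some $T'$. Hence the $\y_T$ span a direct summand $\I$, and the other generators span a complement $\I'$.

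The domain from $\y_T$ to $\y_{T'}$ is $\sum_{v\in T}D_v-\sum_{v\in T'}D_v$, and it has index $|T|-|T'|$. By (F1) and (F2),
\[ \partial\y_T=\sum_{v\in T}\pm\,\y_{T-v}. \]
The only cycles with coefficients $\pm1$ on the boundary of a simplex are the two fundamental cycles. By induction on $|T|$, we can therefore change the signs of the $\y_T$ to make this the usual simplicial differential.

By (\ref{onto}), $C(\B_0)$ is not acyclic. Proposition~\ref{bottom} then identifies its homology with the lowest nonzero group of $\HFK(J)$. The genus one diagram for $J$ shows that this group is $\Z$ and maps isomorphically to $\HF(S^3)$. Together with (\ref{onto}), this proves the remaining claims.
\end{proof}

\section{Torsion and Surgeries}

\subsection{The lowest level}
To pass from $\widehat X$ to $X$, we tether the leaves.

\begin{prop}\label{low}
There is a knot $K$, of genus $g$, with a diagram having no generators below level $-g$, such that $F_{-g}$ is chain homotopy equivalent to $\tC(X)\oplus N$ for some complex $N$. Identifying $\CF(S^3)$ with $\Z$, the inclusion of $F_{-g}$ is homotopic to $\pm\pi_\sigma$ on $\tC(X)$ and to zero on $N$.
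\end{prop}

\begin{proof}
For each loose edge $f$, draw a short properly embedded arc $c_f\subset\Sigma_0$ through the two initial quadrants at $t_f$. There are an even number of these arcs. Attach a square to $\Sigma_0$ by bands which run from the ends of the $c_f$ to its bottom edge. Prolong the arcs through the bands and straight up to the top edge $E$. We order the bands so that the ends appear along $E$ in the pattern of a bouquet. Add more bands, away from $E$, to get $\Sigma_1$, and close up so that $E$ lies on the central disk of $S$ between two blocks.

If a closing curve crosses $c_f$, slide it along $c_f$ and over $\alpha_f$ or $\beta_f$, starting with the crossings nearest $t_f$. This removes all such crossings. Joining the ends of the $c_f$ to $w$ now makes them tethers, which together with $\B_0$ form a bouquet $\B$.

The generator $\y_T$ contains every $t_f$ exactly when $T$ contains no leaves. So $C(\B)=\tC(X)\oplus N$, with $\tC(X)\subset\I$ and $N\subset\I'$. Now take $K=K(\B)$ and apply Propositions~\ref{bottom} and \ref{model}. The lowest level has nonzero homology, so it is $-g$ by \cite{OS3}.
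\end{proof}

\noindent{\bf Example 1.} Let $X$ be a barycentrically subdivided Moore space with $H_1(X)=\Gamma$, a nontrivial finite group. Attach an extra edge $\sigma$ by one of its ends. Then $\Gamma$ is a summand of $\HFK(K,-g)\cong\HFK(K,g)$, which proves the second part of Theorem~\ref{T2}. Note that $\pi_\sigma$ is a coboundary.

\smallskip\noindent{\bf Example 2.} Attach two disks to a circle, by maps of degrees $n$ and $1$. Let $X$ be a flag triangulation of the result, and let $\sigma$ be a triangle in the second disk. Over any field, $\widetilde H_*(X)$ has rank one and $\pi_\sigma$ is multiplication by $\pm n$. Thus $\tau_p(K)=-g$ if and only if $p$ does not divide $n$.

\subsection{Proof of Theorem~\ref{T4}}
Let $\overline K$ be the mirror of the knot in Proposition~\ref{low}. Its complex is the dual one. The top quotient $T$ therefore has the cochain complex of $X$ as a summand, and the image $t\in H_*(T)$ of the generator of $\HF(S^3)$ is $\pm[\pi_\sigma]$.

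Inside $CFK^\infty(\overline K)$, put $B^-=C\{i\le0\}$ and $A_s^-=C\{i\le0,\ j\le s\}$. The complex $A^-_s$ computes $HF^-$ of large surgery \cite{OS2,Ra}. There are no generators above level $g$, so we have an exact sequence of complexes of $\Z[U]$-modules
\[ 0\to A^-_{g-1}\xrightarrow{\ v\ }B^-\to T\to0, \]
where $U$ acts by zero on $T$. Since $B^-$ is homotopy equivalent to $\Z[U]$, the map $B^-\to T$ is determined up to homotopy by $t$.

Over a field, $h_{g-1}$ is the dimension of the cokernel of $v_*$. So it is $1$ if $t\ne0$ and $0$ otherwise. Example 2 proves the second statement.

In Example 1 we have $t=0$. Thus $A^-_{g-1}$ is quasi-isomorphic over $\Z[U]$ to $B^-\oplus T[-1]$, with $v$ the projection. Taking the derived quotient by $U$, we find that $\widehat A_{g-1}$ has two shifted copies of $T$ as summands, and that $\hat v$ vanishes on them.

By the integer surgery formula \cite{OS4}, $\CF$ of $+1$ surgery is the cone of a map
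\[ \bigoplus_{|s|<g}\widehat A_s\to\bigoplus_{1-g<s<g}\widehat B_s, \]
whose only component on $\widehat A_{g-1}$ is $\hat v$. So $H_*(T)$ is a summand of $\HF$. It has $H^2(X)\cong\Gamma$ as a summand. \qed

\section{Weights and Winding}

We now put a second filtration on $\I$, and then convert it into the Alexander filtration of a knot. A \emph{weight} is a function $\omega$ from the vertices of a simplicial complex to the nonnegative integers. It filters the chain complex by $A(T)=\sum_{v\in T}\omega(v)$.

\subsection{Weights}
\begin{prop}\label{weights}
For any weight $\omega$ on $\widehat X$, there is a diagram for $S^3$ with basepoints $w,z,z_0$ and the following properties. The inclusion into $\CF$ of the lowest level $F$ of $A_z$ is a quasi-isomorphism. When filtered by $A_{z_0}$, the complex $F$ is equivalent, up to a shift, to the sum of $(\tC(\widehat X),\omega)$ and an acyclic complex.
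\end{prop}

\begin{proof}
Near one initial corner of each $D_v$, draw $\omega(v)$ parallel arcs in $\Sigma_0$ which cut off the corner. Each runs from the boundary into $D_v$ through the $\beta$ side, out through the $\alpha$ side, and back to the boundary. Join all these arcs end to end by new bands, forming one oriented arc $\eta$. Put $z_0$ on $\eta$ after its last crossing. Add more bands to get $\Sigma_1$, and close up as in Section 4.2.

Now push every $\alpha$ curve which crosses $\eta$ before $z_0$ forward along $\eta$, in nested fingers, until it has passed $z_0$. The $\y_T$ are still generators. The domain $D_v$ acquires $\omega(v)$ fingers, each covering $z_0$ once. So $A_{z_0}(\y_T)=\sum_{v\in T}\omega(v)$, up to a constant.

We claim that the $\y_T$ still span a summand of $C(\B_0)$. As before, we need only consider domains which are bounded by graph curves and vanish near $S$. Let $\kappa$ be the union of the cocores of the bands used to form $\eta$, oriented so that $\eta$ crosses each one positively. The $\beta_e$ miss $\kappa$, and a path on $\alpha_e$ between two old intersection points has intersection number zero with it. A new intersection point lies on a finger which has passed over at least one of the bands. So a path on $\alpha_e$ from an old point to a new one has positive intersection number with $\kappa$.

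The boundary of our domain has intersection number zero with $\kappa$. Hence if one of its ends is $\y_T$, the other uses only old points. Undoing the isotopy, we see from the proof of Proposition~\ref{model} that the other end is some $\y_{T'}$. This proves the claim. It also shows that the maps and homotopies of (F3) preserve the span of the $\y_T$.

A class from $\y_T$ to $\y_{T'}$ has index $|T|-|T'|$. Its multiplicity at a point of $D_v$ away from $\eta$ is $[v\in T]-[v\in T']$. Thus on the span of the $\y_T$, the maps of (F3) are diagonal and the homotopies vanish. They give an isomorphism of complexes from the old summand to the new one, taking $\y_T$ to $\pm\y_T$.

By (F3) and Proposition~\ref{model}, $C(\B_0)\to\CF$ is still a quasi-isomorphism, and the complementary summand is acyclic. Finally, apply Proposition~\ref{bottom} to $\B_0$.
\end{proof}

\subsection{Winding}
The next step replaces the two filtrations by a single one, which is approximately $A_{z_0}+kA_z$ for large $k$.

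\begin{prop}\label{wind}
Suppose a diagram for $S^3$ has basepoints $w,z,z_0$, and that the inclusion into $\CF$ of the lowest level $F$ of $A_z$ is a quasi-isomorphism. Then there is a knot $K$ such that $\CFK(K)$ is, up to a shift, the filtered direct sum of $(F,A_{z_0})$ and an acyclic complex.
\end{prop}

\begin{proof}
Let $J$ be the knot defined by $(w,z)$. Normalize the gradings so that $A_z$ has minimum $0$ and $0\le A_{z_0}\le c$ on all generators. Put $k=c+2$.

\smallskip\noindent\emph{Step 1: the diagram.}
Remove small disks around $w$ and $z$ and join their boundaries by a tube. Its meridian $\mu$ is a new $\alpha$ curve, which divides the tube into a $w$-half and a $z$-half. Take an arc from $w$ to $z$ which misses $\beta$, and close it up over the tube to get a new $\beta$ curve $\lambda$, meeting $\mu$ in one point $p$. Take an embedded arc from $w$ to $z$ which misses $\alpha$ and passes through $z_0$. Close it up parallel to $\lambda$ to get a curve $\gamma$.

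Put $w$ in the initial quadrant at $p$ which lies in the $w$-half, and put $z$ just across $\mu$ from it. Let $m$ be a meridian of the $w$-half, beyond $w$. Give $\lambda$ a large number $n$ of full twists about $m$, turning toward the side on which $w$ lies. The curves $\mu$ and $\lambda$ cancel, and $(w,z)$ represents $J$.

Choose coordinates $(t,s)\in(\mathbf R/\Z)\times[0,1]$ on a narrow annulus around $\gamma$. We arrange that $\mu$ crosses it along $t=0$, that $t$ increases into the $w$-half, and that the $\beta$ curves cross it in segments on which $t$ is constant. The first $n$ of these segments are the turns of $\lambda$. Let $z_0=(t_0,\frac12)$, with $0<t_0<1$.

Replace the segment $t=0$ of $\mu$ by the graph $t=\psi(s)$. Here $\psi$ rises monotonically from $\psi(0)=0$ to a value $\psi(\frac12)$ just above $k-1+t_0$, and then falls monotonically to $\psi(1)=0$. The new curve $\mu'$ is embedded, and has a long finger winding around the annulus. The isotopy from $\mu$ to $\mu'$ crosses $z_0$ a total of $k$ times and misses $w$ and $z$. So $(w,z)$ still represents $J$. Let $K$ be the knot represented by $(w,z_0)$. In the new diagram, write $A$ and $A'$ for the gradings defined by $z$ and $z_0$.

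\smallskip\noindent\emph{Step 2: the gradings.}
An old domain $D$ with $n_w=0$ extends to the new diagram. We give it multiplicity $0$ on the $w$-half and $n_z(D)$ on the $z$-half, and add $n_z(D)$ times the region swept out by the isotopy. So for each old generator $\y$ we may normalize
\[ A(p\times\y)=A_z(\y),\qquad A'(p\times\y)=A_{z_0}(\y)+kA_z(\y). \]

On its first lap, the finger meets the $j$th turn of $\lambda$ in two points: $q_j$, where $\lambda$ enters the finger, and $r_j$, where it leaves. Put $r_0=p$. The arc of $\lambda$ from $r_{j-1}$ to $q_j$ cuts off a bigon $E_j$, which lies outside the finger, against its base. This bigon contains $w$ once and misses $z$ and $z_0$. The part of the finger beyond the $j$th turn is an immersed bigon with corners $q_j$ and $r_j$. It covers $z_0$ a total of $k$ times and misses $w$ and $z$.

By our choice of $w$, the point $p$ is the initial corner of $E_1$, so $q_1$ is its terminal corner. The local picture is the same at every $q_j$, and the two bigons there occupy opposite quadrants. Thus both of them end at $q_j$. It follows that for $1\le j\le n$,
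\begin{align*}
A(q_j\times\y)&=A(r_j\times\y)=A_z(\y)+j,\\
A'(r_j\times\y)&=A'(p\times\y)+(k+1)j,\\
A'(q_j\times\y)&=A'(r_j\times\y)-k.
\end{align*}

Every other generator $\x$ has its $\mu'$ coordinate farther along the finger. We claim that $A(\x)$ and $A'(\x)$ are at least $n-M$, where $M$ is independent of $n$. To see this, apply the inverse twists to the whole picture, so that $\lambda$ is straight and the finger winds $n$ times around the tube on each lap.

A difference of gradings is the value of a homomorphism $H_1(\Sigma-\{w,z,z_0\})\to\Z$ on a cycle made of paths along the $\alpha$ and $\beta$ curves. This homomorphism is determined by its values on boundaries and by the fact that it kills the attaching curves. The homology classes of these curves do not depend on $n$, so neither does the homomorphism. Join $\x$ to a fixed $p\times\y$, using a path along one side of the finger on $\mu'$. Up to an error in a finite set independent of $n$, the resulting cycle is homologous to $\nu$ turns around $m$, where $\nu\geq n$ is the number of turns made by this path. By the formulas above, each turn adds $1$ to $A$ and $k+1$ to $A'$. This proves the claim.

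Take $n>M+c+1$. Let $P$ and $Q$ be spanned by the generators $p\times\y$ and $q_1\times\y$, respectively, with $\y$ in $F$. Then $P$ is the lowest level of $A$, and $L=P\oplus Q$ is the level $A'\le c+1$.

\smallskip\noindent\emph{Step 3: the splitting.}
The domains between generators of $P$ are the old domains, and they vanish on the tube. By (F1) and the uniqueness of orientations, $(P,A')\cong(F,A_{z_0})$. In particular, $P$ is not acyclic. Since it is the lowest level for $J$, the invariance of $\CFK(J)$ shows that $P\to\CF$ is a quasi-isomorphism.

Write the differential on $CF^-$ as $\partial+U\Phi+\cdots$, so that $\Phi$ counts disks with $n_w=1$. Then $\partial\Phi+\Phi\partial=0$. The map $\Phi$ raises the homological degree by one, and raises $A'$ by at most one. Hence $\Phi(P)\subset L$.

The domain with $n_w=1$ from $p\times\y$ to $q_1\times\y'$ is the disjoint union of $E_1$ and the old domain from $\y$ to $\y'$. By (F1) and (F2),
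\[ \Phi(p\times\y)=\pm\,q_1\times\y+\xi, \]
where $\xi\in P$ has filtration at most $A'(q_1\times\y)$. So $L=P\oplus\Phi(P)$ as filtered complexes, and the homology of $\Phi(P)$ is $\Z$ in degree $1$.

Choose a chain retraction $\rho_0\colon\CF\to P$. The homology of $P$ is $\Z$ in degree $0$, so the restriction of $\rho_0$ to $\Phi(P)$ is null-homotopic. Extend a null-homotopy $H$ by zero on $P$ and on the generators outside $L$. Then $\rho=\rho_0-\partial H-H\partial$ is a chain retraction onto $P$ which vanishes on $\Phi(P)$. It is filtered on $L$. It is also filtered on the other generators, since they all lie above every level of $P$. Thus $\CFK(K)=P\oplus\ker\rho$, and $\ker\rho$ is acyclic.
\end{proof}

\section{Realizing a Filtered Complex}

\subsection{Weighted flag complexes}
It remains to see that weighted flag complexes are sufficiently general.

\begin{lem}\label{flag}
Let $C$ be a filtered complex with $H_*(C)\cong\Z$. There are a flag complex $X$, a weight $\omega$, and a maximal simplex $\sigma$ such that $(\tC(X),\omega)\simeq C$ up to shifts, and $\pi_\sigma$ is a quasi-isomorphism.
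\end{lem}

\begin{proof}
Shift $C$ so that its levels lie between $0$ and $m$, its generators have degree at least $4$, and its homology has degree $d$. We first realize it by a filtered space.

Choose a quasi-isomorphism $\varphi\colon C\to\Z$. Adjoin a generator $s$ of level $0$ and degree $d-1$, and replace $\partial x$ by $\partial x+\varphi(x)s$. The resulting complex $C'$ is acyclic. By Smith normal form, each $F_kC'$ is the reduced cellular chain complex of a wedge $M_k$ of spheres and Moore spaces. Any chain map between two such complexes is induced by a cellular map. Indeed, the cycles are spanned by spheres, and the relative Hurewicz theorem lets us extend over the remaining cells. So the inclusions $\Z s\subset F_0C'\subset\dots\subset F_mC'$ are realized by maps
\[ S^{d-1}\to M_0\to\dots\to M_m. \]

Let $Y_k$ be the mapping telescope as far as $M_k$, with a $d$-ball glued to the initial sphere. The filtered chain complex of $Y=Y_m$ is equivalent to $C'\oplus\Z e$, where $e$ has level $0$ and $\partial e=s$. Cancelling $e$ and $s$ leaves $C$. By simplicial approximation, we may take the $Y_k$ to be simplicial complexes. After barycentric subdivision, $Y$ is flag and the level of a simplex is the largest level of its vertices. (The empty simplex has level $0$.) Let $\sigma_0$ be a $d$-simplex of the ball. It is maximal, and $\pi_{\sigma_0}$ is a quasi-isomorphism because the telescope is acyclic.

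We now turn this maximum into a sum. For $1\le j\le m$, let $V_j$ be the disjoint union of a vertex $a_j$ and an edge $[b_j,u_j]$, and let $W_j\subset V_j$ consist of the two vertices $a_j,b_j$. Give $b_j$ weight $1$, and give all other vertices, including those of $Y$, weight $0$. Define $\epsilon\colon\tC(V_j)\to\Z$ to be $1$ on $b_j$ and $u_j$ and zero on all other simplices. It is a filtered equivalence from $\tC(V_j)$ to $\Z$ in level $0$, and from $\tC(W_j)$ to $\Z$ in level $1$.

Let $X$ be the flag complex obtained from the join $Y*V_1*\dots*V_m$ by deleting the edges from $u_j$ to the vertices of $Y$ with level at least $j$. A simplex of $Y$ with level $k$ is joined in $X$ to exactly the simplices of
\[ W_1*\dots*W_k*V_{k+1}*\dots*V_m. \]
So $1\otimes\epsilon\otimes\dots\otimes\epsilon$ is a filtered map $\tC(X)\to\tC(Y)$. It is a filtered equivalence over each simplex of $Y$. Filtering by the dimension of that simplex, we see that it is a filtered equivalence.

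Finally, $\sigma=\sigma_0\cup\{a_1,\dots,a_m\}$ is maximal in $X$. If $\zeta$ generates $\widetilde H_d(Y)$, then $\zeta*(b_1-a_1)*\dots*(b_m-a_m)$ generates $\widetilde H_*(X)$, and its coefficient on $\sigma$ is $\pm1$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{T1}]
The condition is necessary, since $\HF(S^3)$ is $\Z$ in degree $0$. Conversely, take $X$, $\omega$ and $\sigma$ from Lemma~\ref{flag}. Form $\widehat X$, and give each leaf a weight greater than the sum of all the weights on $X$. Then $\tC(X)$ is a filtration level of $\tC(\widehat X)$. Its inclusion is a quasi-isomorphism, because $\pi_\sigma$ is a quasi-isomorphism on both complexes. By Lemma~\ref{retract}, it is a filtered summand with acyclic complement.

Propositions~\ref{weights} and \ref{wind} now give a knot whose complex is equivalent to the sum of a shifted copy of $C$ and an acyclic complex. The shift in homological degree is zero, since both homologies lie in degree $0$. The complexes of the two trefoils are the sums of an acyclic complex and a copy of $\Z$ in level $\pm1$. Connected sum with a suitable number of trefoils therefore removes the shift in filtration.
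\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Only the first statement remains. For each Alexander grading $a$, choose a free complex $E_a$ whose homology is the given graded group. Form the cone of the identity map from a copy of $E_a$ in level $a+1$ to a copy in level $a$. Apply Theorem~\ref{T1} to the sum of these cones and one copy of $\Z$ in degree $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $C=\CFK(K)$. Suppose $p$ does not divide the order of the torsion in any $H_*(F_kC)$ or $H_*(C/F_kC)$. The long exact sequences then show that $H_*(F_kC)\to H_*(C)$ has the same rank in characteristics $p$ and $0$. This proves necessity.

The numbers $\tau_p$ are defined for any filtered complex with homology $\Z$. They are unchanged by adding acyclic summands, add under tensor product, and change sign under duality. By Theorem~\ref{T1}, it suffices to realize generators of the group of sequences by complexes.

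A copy of $\Z$ in level $1$ gives the constant sequence $1$. For a prime $p$, take generators $a,b$ of degree $0$ and $e$ of degree $1$, with
\[ A(a)=0,\qquad A(b)=A(e)=1,\qquad \partial e=a-pb. \]
The homology is generated by $b$, and $[a]=p[b]$. So $\tau_p=1$, while $\tau_q=0$ for every $q\neq p$.
\end{proof}

\end{document}
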